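\documentclass[12pt]{amsart}
\usepackage{fullpage,amsmath,amsthm,amssymb}
\usepackage{hyperref}

\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{corollary}[subsection]{Corollary}
\newtheorem{proposition}[subsection]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[subsection]{Definition}
\newtheorem{question}[subsection]{Question}
\newtheorem{remark}[subsection]{Remark}
\numberwithin{equation}{subsection}

\def\QQ{\mathbb{Q}}
\def\ZZ{\mathbb{Z}}
\def\FF{\mathbb{F}}
\def\CC{\mathbb{C}}
\def\TT{\mathbb{T}}
\def\calH{\mathcal{H}}
\def\calB{\mathcal{B}}
\def\calN{\mathcal{N}}
\def\calO{\mathcal{O}}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Div}{Div}
\DeclareMathOperator{\Pic}{Pic}
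\DeclareMathOperator{\tr}{tr}

\begin{document}

\title{Cyclic $p$-power isogenies over number fields: polynomial bounds in the degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $p$ be an odd prime, and let $E$ be an elliptic curve without complex
multiplication over a number field of degree $d$, with a rational cyclic
subgroup of order $p^n$. We prove that $p^n=O_p(d^{4/3})$ unless two of the
curves along the isogeny are interchanged by a Galois automorphism. In
particular this bound holds whenever $d$ is odd. Over arbitrary number fields we
obtain $p^n=o(d^2)$, which is false for curves with complex multiplication. No
condition is imposed on the height or the reduction of $E$, or on the
ramification of $p$. The proof uses $p$-adic deformations to bound the part of a
modular Jacobian that has root number $+1$ and positive rank, kills pieces of it
by correspondences of bounded degree, and compares the result with the gonality.
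\end{abstract}
\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $p$ be an odd prime. The cyclic isogenies of elliptic curves over $\QQ$ are
known, by Mazur's theorem \cite{Maz} and its completion by Kenku. Over number
fields of growing degree much less is understood. The order of a rational torsion
point is bounded explicitly in terms of the degree by Merel \cite{Mer} and Parent
\cite{Par}, but their arguments do not extend to rational cyclic subgroups.

This paper treats cyclic subgroups of $p$-power order. We bound their order by an
explicit power of the degree of the field, up to a constant depending only on $p$.

\subsection{Uniform bounds for isogenies}
Throughout, \emph{non-CM} means without complex multiplication over $\bar\QQ$.
The following qualitative statement is a special case of the uniform open image
theorem of Cadoret and Tamagawa.

\begin{theorem}[\cite{CT}]\label{thm-CT}
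For each $d\geq1$ there is a constant $I(p,d)$ such that, for every non-CM
elliptic curve $E$ over a number field $F$ of degree at most $d$, the image of
$G_F$ in $\PGL_2(\ZZ_p)$ given by the Tate module has index at most $I(p,d)$.
\end{theorem}

Hence the order $p^n$ of an $F$-rational cyclic subgroup is bounded in terms of
$p$ and $d$. The proof rests on Faltings' theorem, in the manner of Frey
\cite{Fre}, and gives no rate of growth in $d$. Isogeny estimates such as
\cite{GR} are polynomial in $d$, but they also involve the height of $E$.

\begin{question}\label{question}
How fast can $p^n$ grow with $d$? Is it bounded by a power of $d$, and by which
one?
\end{question}

Every curve over $\QQ$ acquires such a subgroup over a field of degree at most
$(p+1)p^{n-1}$, so the exponent is at least $1$.

\subsection{Statement of the main results}
Let $F$ be a number field of degree $d$, let $E/F$ be a non-CM elliptic curve, and
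let $C\subset E$ be an $F$-rational cyclic subgroup of order $p^n$. For
$0\leq i\leq n$ put $j_i:=j(E/C[p^i])\in F$.

\begin{definition}\label{def-M}
Let $d_0:=\min_i[\QQ(j_i):\QQ]$. Let $M$ be the largest of the numbers $p^{b-a}$,
with $0\leq a\leq b\leq n$, for which some element of $G_\QQ$ interchanges $j_a$
and $j_b$. Thus $M=1$ if no two distinct $j_i$ are interchanged.
\end{definition}

\begin{theorem}\label{thm-main}
For every odd prime $p$ there is a constant $C_p$ such that, for all $(F,E,C)$ as
above,
\[
p^n\leq C_p\,M^{1/2}\,d^{4/3}
\qquad\text{and}\qquad
p^n\leq C_p\,d_0^{-2/3}\,d^{2}.
\]
\end{theorem}

\begin{corollary}\label{cor-main}
Keep the above notation.
\begin{enumerate}
\item If $F$ has no subfields $F_0\subset F_1$ with $[F_1:F_0]=2$, for instance if
$d$ is odd, then $p^n\leq C_p\,d^{4/3}$.
\item As $d\to\infty$ we have $p^n=o(d^2)$, uniformly over all number fields $F$
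of degree $d$ and all non-CM curves $E/F$.
\end{enumerate}
\end{corollary}

\begin{remark}
Part (2) fails for CM curves, even if $p$ is inert in the CM field. A curve with
CM by the order of conductor $p^m$ in a fixed imaginary quadratic field has a
cyclic isogeny of degree $p^{2m}$ to another such curve, passing through a curve
with maximal order. This isogeny is defined over a field of degree $O(p^m)$.
\end{remark}

\begin{remark}
These results answer the second part of Question~\ref{question} affirmatively,
but they do not determine the optimal exponent, which we expect to be $1$. We
cannot remove the factor $M^{1/2}$. It comes from points on the curves
$X_0^+(p^s)$, whose newforms all have root number $-1$. The exponent $4/3$ is
discussed in Remark~\ref{rmk-small-p}. We do not treat $p=2$, and we do not make
$C_p$ explicit.
\end{remark}

\subsection{Overview of the proof}
Let $x$ be a closed point of $X_0(p^n)$ and $w$ the Atkin--Lehner involution. The
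new part of $x-wx$ is a rational divisor $D$. Up to torsion, its class involves
only newforms of root number $+1$ and positive Mordell--Weil rank. We call these
newforms \emph{exceptional}.

Let $X_m$ be the modular curve with Galois group $\PGL_2(\ZZ/p^m)$ over the
$j$-line. Its Jacobian has dimension about $p^{3m}$. Our first step shows that
the exceptional part is much smaller.

\begin{theorem}[Theorem~\ref{thm-dim}]
The exceptional part $B_m$ of the Jacobian of $X_m$ has dimension $O(p^{2m})$.
\end{theorem}

Exceptional forms lie in a closed subset of the spectrum of a $p$-adic Hecke
algebra. This subset misses the level one forms of weight divisible by four,
because their central values do not vanish (Proposition~\ref{prop-level-one}). It
therefore supports only a torsion Iwasawa module, and we count as Calegari and
Emerton do in \cite{CE}. The behaviour of self-dual Selmer groups in such
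families is also the subject of \cite{BKNO}, whose results we do not use.

The second step takes $m=\lceil n/2\rceil$ and decomposes $B_m$ under the abelian
subgroup of $\PGL_2(\ZZ/p^m)$ of half depth. These are the characters that
underlie the minimal vectors of \cite{HNS}. Each relevant piece has
\emph{bounded} dimension over a large cyclotomic field, a situation considered by
Hida \cite{Hid} for ordinary families. Cyclotomic integers with bounded conjugates
are short sums of roots of unity, so the piece is killed by a correspondence of
bounded degree.

Projecting $D$ to one piece multiplies its degree by about $p^{n/4}$. If
$\deg x$ is a small multiple of $p^{3n/4}$, we obtain a principal divisor of
degree below the gonality, which must vanish. The device of killing a divisor
class by a Hecke correspondence and invoking the gonality is taken from work on
torsion points, see \cite{DKSS,DS}. The outcome is the following dichotomy.

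\begin{proposition}[Proposition~\ref{prop-dichotomy}]
There is a constant $c>0$ such that every noncuspidal non-CM closed point
$x\in X_0(p^n)$ of degree at most $c\,p^{3n/4}$ has one of two properties. Either
one of the degeneracy maps divides its degree by $p$, or the closed point of
$X_0(p^{n-2})$ obtained by removing both ends of the isogeny is stable under $w$.
\end{proposition}

Theorem~\ref{thm-main} follows by shortening the isogeny one step at a time.

\subsection*{Notation}
The odd prime $p$ is fixed, and all implied constants depend only on $p$. We fix
embeddings of $\bar\QQ$ in $\CC$ and in $\bar\QQ_p$. We write $G_S$ for the Galois
group of the maximal extension of $\QQ$ unramified outside $\{p,\infty\}$.

Put $K:=\PGL_2(\ZZ_p)$ and $K_m:=\ker(K\to\PGL_2(\ZZ/p^m))$. For $m\geq1$, let
$Y_m/\QQ$ be the coarse moduli curve of elliptic curves with a basis of the
$p^m$-torsion up to scalars, and let $X_m$ be its compactification. It has two
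geometric components, and $K/K_m$ acts on it over $\QQ$. We put
$J_m:=\Pic^0(X_m)$.

For a newform $f$ of weight $k$, trivial character and level a power of $p$
(possibly $1$), let $V_f$ be the absolutely irreducible $p$-adic representation of
$G_S$ on which arithmetic Frobenius at $\ell$ has trace $\ell^{1-k/2}a_\ell(f)$
and determinant $\ell$. Thus $V_f\simeq V_f^*(1)$. If $k=2$, then $A_f$ is the
associated abelian variety.

\section{Central values in level one}

In this section we prove the nonvanishing statement needed in
\S~\ref{section-exceptional}. We know of no published proof, so we include one.

\subsection{Modular forms modulo two}
Let $\Delta=\sum_{n\geq1\text{ odd}}q^{n^2}\in\FF_2[[q]]$. The reductions of the
integral modular forms of level one make up $\FF_2[\Delta]$. By
\cite[Th\'eor\`eme~5.4]{Ser}, a form of even weight on $\Gamma_0(2^s)$ with
integer coefficients is a $2$-adic modular form of level one, so its reduction
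also lies in $\FF_2[\Delta]$.

Let $\mathcal F$ be the span of the odd powers of $\Delta$. Nicolas and Serre
\cite{NS} proved that the completed Hecke algebra of $\mathcal F$ is
$\FF_2[[T_3,T_5]]$. In particular, for $h\in\mathcal F\otimes\bar\FF_2$ and odd
$n$, we have $T_nh=P(T_3,T_5)h$ for some polynomial $P$.

\begin{proposition}\label{prop-level-one}
Let $f$ be a cuspidal eigenform of level one and weight $k\equiv0\pmod4$. Then
$L(f,k/2)\neq0$.
\end{proposition}

\begin{proof}
Put $\kappa=k/2$. Let $g=\sum c(n)q^n$ be the corresponding eigenform in Kohnen's
plus space of weight $\kappa+1/2$, scaled to have coefficients in a number field.
By \cite[Theorem~1]{KZ}, for a positive fundamental discriminant $D$, including
$D=1$, we have $c(D)=0$ if and only if $L(f\otimes\chi_D,\kappa)=0$. Moreover
$c(n^2)$ is a multiple of $c(1)$ for every $n$. Suppose that $L(f,\kappa)=0$, so
that $c(n^2)=0$ for all $n$.

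The root number of $f$ is $+1$. By \cite[Theorem~B]{FH}, there is a quadratic
character $\chi_D$, locally trivial at $2$ and $\infty$, with
$L(f\otimes\chi_D,\kappa)\neq0$. Hence
\[
g_1:=\sum_{n\equiv1\ (8)}c(n)q^n\neq0.
\]
This series is the average of the twists of $g$ by the characters modulo $8$, all
of which have trivial square. With $\theta=\sum_{n\in\ZZ}q^{n^2}$, the product
$g_1\theta^3$ is therefore a form of even weight $\kappa+2$ on some
$\Gamma_0(2^s)$.

Scale $g_1$ so that its reduction $h$ at a prime above $2$ is defined and nonzero.
Since $\theta\equiv1\pmod2$, we have $h\in\bar\FF_2[\Delta]$. The exponents
occurring in $\Delta^i$ are congruent to $i$ modulo $8$, so
$h\in\mathcal F\otimes\bar\FF_2$.

An integer $3^i5^j$ is congruent to $1$ modulo $8$ only if it is a square. Thus
the coefficient of $h$ at every $3^i5^j$ vanishes, and $a_1(P(T_3,T_5)h)=0$ for
every polynomial $P$. It follows that $a_n(h)=a_1(T_nh)=0$ for every odd $n$. This
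contradicts $h\neq0$.
\end{proof}

\section{Newforms of root number $+1$ and positive rank}\label{section-exceptional}

In this section we bound the exceptional part of $J_m$. We separate exceptional
forms from the forms of Proposition~\ref{prop-level-one} by Galois cohomology in
\S~\ref{subsection-H2}. We place both in one Hecke module in
\S~\ref{subsection-symbols}, and we count in \S~\ref{subsection-count}.

\begin{definition}
A newform $f$ of weight two, trivial character and $p$-power level is
\emph{exceptional} if its root number is $+1$ and $A_f(\QQ)$ is infinite. The set
of exceptional forms is stable under Galois conjugation. Let $B_m\subset J_m$ be
the abelian subvariety whose complex homology is the sum of their eigenspaces for
the operators $T_\ell$, $\ell\neq p$. It is defined over $\QQ$ and is stable under
$K$ and under these operators.
\end{definition}

\begin{theorem}\label{thm-dim}
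We have $\dim B_m=O(p^{2m})$.
\end{theorem}

\subsection{Galois cohomology}\label{subsection-H2}
We use two results on the Bloch--Kato Selmer group $H^1_{\mathrm f}(\QQ,V_f)$.
\begin{itemize}
\item If $L(f,k/2)\neq0$, then it vanishes (Kato, \cite[Theorem~14.2]{Kat}).
\item If $f$ has weight two and $p$ is odd, then its dimension is even if and only
if the root number of $f$ is $+1$ (Nekov\'a\v r, \cite[Theorem~B]{Nek}).
\end{itemize}

\begin{lemma}\label{lem-H2}
\begin{enumerate}
\item If $f$ has level one and weight divisible by $4$, then $H^2(G_S,V_f)=0$.
\item If $f$ is exceptional, then $H^2(G_S,V_f)\neq0$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) By Proposition~\ref{prop-level-one} and Kato's theorem, the Selmer group
vanishes. Hence $H^1(G_S,V_f)\to H^1(\QQ_p,V_f)$ is injective. By Poitou--Tate
duality, $H^2(G_S,V_f)$ then injects into
$H^2(\QQ_p,V_f)\simeq H^0(\QQ_p,V_f)^*$. This group is zero, because $V_f$ is
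crystalline and its Frobenius eigenvalues are Weil numbers of odd weight.

(2) The Kummer map shows that the Selmer group is nonzero. By Nekov\'a\v r's
theorem it has dimension at least $2$. Since $V_f$ is odd and irreducible, the
Euler characteristic formula gives $\dim H^2(G_S,V_f)=\dim H^1(G_S,V_f)-1\geq1$.
\end{proof}

\subsection{Continuous modular symbols}\label{subsection-symbols}
Let $C(K)$ be the Banach space of continuous functions $K\to\QQ_p$. Integer
matrices of determinant prime to $p$ act on it by left translation, and $K$ acts
on it by right translation. Put
\[
\calH:=\Hom_{\SL_2(\ZZ)}\bigl(\Div^0(\mathbb P^1(\QQ)),C(K)\bigr).
\]
This space carries commuting actions of $K$ and of the $T_\ell$ for $\ell\neq p$.
Let $\sigma$ and $\tau$ be the usual generators of $\PSL_2(\ZZ)$, of orders $2$
and $3$. By Manin's relations, evaluation at $(\infty)-(0)$ identifies $\calH$
with the closed subspace
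\[
\{\phi\in C(K):(1+\sigma)\phi=0,\ (1+\tau+\tau^2)\phi=0\}.
\]
Its unit ball $\calH^\circ$ is stable under the $T_\ell$.

The space $\calH$ contains two kinds of classical symbols. First, $\calH^{K_m}$ is
$H^1_c(Y_m(\CC),\QQ_p)$. As a Hecke module it is semisimple, and it is the sum of
$H^1(X_m(\CC),\QQ_p)$ and an Eisenstein part. Second, for even $k\geq4$ and
$W_k:=\Sym^{k-2}\QQ_p^2\otimes\det^{1-k/2}$, the space $\Hom_K(W_k,\calH)$ is the
space of modular symbols of level one and weight $k$. By the Eichler--Shimura
isomorphism it is the sum of the boundary symbols and two copies of the space of
cusp forms. On it, $T_\ell$ acts as $\ell^{1-k/2}$ times the classical operator.

The union of the $(\calH^\circ)^{K_m}$ is dense in $\calH^\circ$. Indeed, an
element of $\calH^\circ$ factors modulo $p^s$ through some $K/K_m$ with $m\geq1$.
On this set $\sigma$ and $\tau$ act freely. The solutions of Manin's relations on
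$K/K_m$ are thus the $1$-cycles of a finite trivalent graph, and every $1$-cycle
modulo $p^s$ on a graph lifts to an integral one.

Let $\TT_m$ be the $\ZZ_p$-algebra generated by the $T_\ell$ on
$(\calH^\circ)^{K_m}$, and put $\TT:=\varprojlim\TT_m$. By density, $\TT$ acts
continuously on $\calH$. Each newform $f$ occurring above therefore gives a
continuous homomorphism $\lambda_f:\TT\to\bar\QQ_p$ with
$\lambda_f(T_\ell)=\ell^{1-k/2}a_\ell(f)$.

\begin{lemma}\label{lem-ideal}
There is an ideal $I\subset\TT$ such that $\lambda_f(I)=0$ for every exceptional
$f$, and $\lambda_f(I)\neq0$ for every cuspidal eigenform $f$ of level one and
weight divisible by $4$.
\end{lemma}

\begin{proof}
Each $\TT_m$ is reduced. By the Chebotarev theorem, $\TT$ carries a continuous
two-dimensional pseudorepresentation of $G_S$ with Frobenius traces $T_\ell$ and
cyclotomic determinant. Every maximal ideal of $\TT_m$ kills a nonzero vector of
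$\calH^\circ/p$. Since $K_1$ is a pro-$p$ group, it kills a nonzero vector in the
finite space $(\calH^\circ/p)^{K_1}$. Hence $\TT$ is a finite product of local
rings. Each factor is a quotient of a pseudodeformation ring, so $\TT$ is
Noetherian \cite[Proposition~3.7]{Che}.

Let $R$ be the Cayley--Hamilton algebra of this pseudorepresentation, with $G_S$
acting by left multiplication. It is a finite $\TT$-module and the action is
continuous \cite[Proposition~3.6]{WE}. Suppose that $\lambda_f$ and $V_f$ are
defined over a finite extension $L/\QQ_p$. Since $V_f$ is absolutely irreducible,
$R\otimes_{\TT,\lambda_f}L\simeq M_2(L)\simeq V_f^{\oplus2}$
\cite[Theorem~2.22]{Che}.

Put $\calN:=H^2(G_S,R)$. As $p$ is odd, $G_S$ has $p$-cohomological dimension at
most $2$, so $H^2(G_S,-)$ is right exact. Hence
$\calN\otimes_\TT Q=H^2(G_S,R\otimes_\TT Q)$ for every finite $\TT$-module $Q$.
Taking for $Q$ the residue fields shows, by the topological Nakayama lemma, that
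$\calN$ is finitely generated. Taking $Q=\calO_L$ gives
\[
\calN\otimes_{\TT,\lambda_f}L\simeq H^2(G_S,V_f)^{\oplus2}.
\]
Let $I$ be the annihilator of $\calN$. Then $\lambda_f(I)=0$ if and only if
$H^2(G_S,V_f)\neq0$, and Lemma~\ref{lem-H2} applies.
\end{proof}

\subsection{Proof of Theorem~\ref{thm-dim}}\label{subsection-count}
Put $\Lambda:=\ZZ_p[[K]][1/p]$ and $\Lambda_1:=\ZZ_p[[K_1]][1/p]$. The latter is a
Noetherian domain. By \cite{ST}, the continuous dual is an anti-equivalence from
admissible Banach representations of $K$ to finitely generated $\Lambda$-modules.
It sends $C(K)$ to $\Lambda$, and morphisms of admissible representations have
closed image. Let $N$ be the dual of the subspace $\calH[I]$ killed by $I$.

We claim that $N$ is a torsion $\Lambda_1$-module. If it is not, then
$\Hom_\Lambda(N,\Lambda)\simeq\Hom_{\Lambda_1}(N,\Lambda_1)$ is nonzero, and we
obtain a nonzero continuous $K$-equivariant map
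\[
\varphi:C(K)\longrightarrow\calH[I].
\]
Let $\calB\subset\calH$ be the space of boundary symbols. It is the image of
$\Hom_{\SL_2(\ZZ)}(\Div(\mathbb P^1(\QQ)),C(K))=C(U\backslash K)$, where
$U\subset K$ is the upper unipotent subgroup. So $\calB$ is closed. Since $U$ is
infinite, the dual of $\calB$ is $\Lambda_1$-torsion.

For $4\mid k$, Lemma~\ref{lem-ideal} shows that $\Hom_K(W_k,\calH[I])$ consists of
boundary symbols. Thus $\varphi$ sends the matrix coefficients of these $W_k$ into
$\calB$. They span a dense subspace by Lemma~\ref{lem-dense}, so $\varphi$ has
image in $\calB$. Its dual is then a nonzero map from a torsion module to the free
$\Lambda_1$-module $\Lambda$. This is absurd, and the claim follows.

The group $K_1$ is uniform of dimension $3$. By Harris's theorem (\cite{Har}, see
\cite[Theorem~2.1]{BLLS}), the $K_m$-coinvariants of a finitely generated torsion
$\Lambda_1$-module have dimension $O(p^{2m})$. By Lemma~\ref{lem-ideal}, the
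eigenspaces of exceptional forms lie in $\calH[I]$. Therefore
\[
2\dim B_m\leq\dim\calH[I]^{K_m}=\dim N_{K_m}=O(p^{2m}).
\]
This proves the theorem. \qed

\section{Divisors of small mass}

In this section we turn Theorem~\ref{thm-dim} into an identity between divisors.
We give a vanishing criterion in \S~\ref{subsection-criterion}, and we apply it to
the new part of $x-wx$ in Proposition~\ref{prop-key}. We fix a prime
$\ell\in\{3,5\}$ different from $p$.

\subsection{A vanishing criterion}\label{subsection-criterion}
Call a divisor on a modular curve \emph{non-special} if its support contains no
cusps and no CM points. The \emph{mass} of a divisor $D=\sum n_P(P)$ on $X_m$,
written as a sum of geometric points, is
\[
|D|:=\frac1{[K:K_m]}\sum_P|n_P|.
\]
The action of $K$ preserves mass, and $|T_\ell D|\leq(\ell+1)|D|$.

\begin{lemma}\label{lem-criterion}
Let $D$ be a non-special $\QQ$-rational divisor on $X_m$, of degree zero on each
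geometric component. Let $P$ be a monic polynomial with coefficients in
$\ZZ[K/K_m]$. If the class of $P(T_\ell)D$ is torsion and
$|P(T_\ell)D|\leq1/2000$, then $D=0$.
\end{lemma}

\begin{proof}
The abelian variety $J_m$ has good reduction at the odd prime $\ell$, so its
rational torsion injects into $J_m(\FF_\ell)$. Scalars act trivially on $X_m$, so
the Eichler--Shimura relation gives $T_\ell=1+\ell$ on $J_m(\FF_\ell)$. Hence
\[
D_1:=(T_\ell-\ell-1)P(T_\ell)D
\]
is principal, and $|D_1|\leq12/2000<7/800$.

Each geometric component of $X_m$ is uniformized by a congruence subgroup of index
$[K:K_m]/2$ in $\PSL_2(\ZZ)$. By \cite{Abr}, its gonality is at least $7/800$
times this index. Counting zeros and poles, a nonzero principal divisor has mass
at least $7/800$. So $D_1=0$.

Suppose that $D\neq0$, and put $b:=\deg P+1$. The $\ell$-isogeny graph on non-CM
$j$-invariants is a disjoint union of $(\ell+1)$-regular trees. Choose a tree that
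meets the image of the support of $D$, and choose a root in it. Let $j$ be a
vertex of this image farthest from the root, and let $j'$ be a descendant of $j$
at distance $b$.

Every other vertex of the image is at distance more than $b$ from $j'$, and $K$
does not change $j$-invariants. So the part of $D_1$ above $j'$ comes only from
the leading term $T_\ell^b$ applied to the part of $D$ above $j$. The isogeny of
degree $\ell^b$ identifies the fibres of $X_m$ above $j$ and $j'$, so this part is
nonzero. This contradicts $D_1=0$.
\end{proof}

\subsection{The new part of a divisor}\label{subsection-new}
The $p$-isogeny graph on non-CM $j$-invariants is also a union of regular trees. A
noncuspidal non-CM geometric point of $X_0(p^n)$ is the same thing as a path
$(j_0,\dots,j_n)$ without backtracking in this graph. The involution $w$ reverses
the path. The degeneracy maps $\pi_1,\pi_2:X_0(p^n)\to X_0(p^{n-1})$ remove one of
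its ends.

Let $n\geq3$, and let $\pi:X_0(p^n)\to X_0(p^{n-2})$ remove both ends. A fibre of
$\pi$ is a $p\times p$ grid, indexed by the choices of the two ends. The operators
$N_i:=\pi_i^*\pi_{i*}$ sum along its rows and along its columns. On non-special
divisors they therefore commute, satisfy $N_i^2=pN_i$, and are interchanged by
$w$. Put
\[
\Pi:=(p-N_1)(p-N_2).
\]
Then $N_1\Pi=N_2\Pi=0$ and $w\Pi=\Pi w$. We regard a closed point as the sum of
its geometric points.

\begin{proposition}\label{prop-key}
There is a constant $0<c\leq p^{-6}$, depending only on $p$, with the following
property. If $x$ is a non-special closed point of $X_0(p^n)$ of degree at most
$c\,p^{3n/4}$, then $\Pi x=w\Pi x$.
\end{proposition}

\begin{proof}
The condition $c\leq p^{-6}$ forces $n\geq8$. Put
\[
m:=\lceil n/2\rceil,\qquad e:=2m-n\in\{0,1\},\qquad r:=\lfloor m/2\rfloor\geq2.
\]
Suppose that $D:=\Pi(x-wx)$ is nonzero. We will show that $\deg x\gg p^{3n/4}$.

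\smallskip
\emph{Step 1: pulling back to $X_m$.}
Let $H\subset K$ consist of the classes of matrices whose upper right entry is
divisible by $p^{n-m}$ and whose lower left entry is divisible by $p^m$. Then
$X_m/H$ classifies elliptic curves $E$ with independent cyclic subgroups $C_1$ and
$C_2$ of orders $p^{n-m}$ and $p^m$. Sending such a triple to the isogeny
$E/C_1\to E\to E/C_2$ identifies $X_m/H$ with $X_0(p^n)$. We pull $D$ back to an
$H$-invariant divisor on $X_m$, still written $D$. Since $[K:H]>p^n$, we have
\begin{equation}\label{eq-mass}
|D|\leq8p^2\cdot p^{-n}\deg x.
\end{equation}
On $H$-invariant divisors we have $N_i=\sum_{a=0}^{p-1}u_i^a$, where
\[
u_1=\begin{pmatrix}1&p^{n-m-1}\\0&1\end{pmatrix},\qquad
u_2=\begin{pmatrix}1&0\\p^{m-1}&1\end{pmatrix}.
\]

On $X_0(p^n)$ we have $\pi_{1*}D=\pi_{2*}D=0$ and $wD=-D$. So the class of $D$ in
$J_0(p^n)(\QQ)\otimes\QQ$ lies in the sum of the $A_f(\QQ)\otimes\QQ$, taken over
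the newforms $f$ of level $p^n$ with $w$-eigenvalue $-1$. These forms have root
number $+1$, so only exceptional forms contribute. Pullback commutes with the
Hecke operators away from $p$. Hence the class of $D$ on $X_m$ lies in
$B_m(\QQ)\otimes\QQ$.

\smallskip
\emph{Step 2: choosing a character.}
The group $A:=K_{m-r}/K_m$ is abelian of order $p^{3r}$, and it contains $u_1$ and
$u_2$. Choose a complex character $\psi$ of $A$ such that the $\psi$-component of
$D$ is nonzero. Then $\psi$ is trivial on $A\cap H$. Since $N_iD=0$ and
$u_i^p\in H$, each $\psi(u_i)$ has order exactly $p$.

For $X$ of trace zero, write
\[
\psi(1+p^{m-r}X)=\exp\bigl(2\pi i\tr(\xi X)/p^r\bigr),
\]
where $\xi$ is an integer matrix of trace zero, determined modulo $p^r$. The above
conditions say that we may take
\[
\xi=\begin{pmatrix}0&\beta\\\gamma&0\end{pmatrix},\qquad
v_p(\beta)=0,\quad v_p(\gamma)=e.
\]
Put $A_\psi:=\ker\psi$. The quotient $A/A_\psi$ is cyclic of order $p^r$, and its
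subgroup of order $p$ is generated by $u_2$. The group $A\cap H$ contains the
$p^r$ diagonal elements of $A$, so it has index at most $p^r$ in $A_\psi$. Define
\begin{equation}\label{eq-Dprime}
D':=\sum_{g\in A_\psi/(A\cap H)}gD,\qquad\text{so that}\qquad|D'|\leq p^r|D|.
\end{equation}
This divisor is nonzero, because its $\psi$-component is nonzero.

Let $\varepsilon\in\QQ[A]$ be the idempotent attached to the set of characters
with kernel exactly $A_\psi$. Since $D'$ is fixed by $A_\psi$ and killed by
$\sum_au_2^a$, we have $\varepsilon D'=D'$.

\smallskip
\emph{Step 3: the dimension of $W:=\varepsilon H_1(B_m(\CC),\QQ)$.}
An element $g\in\PGL_2(\ZZ/p^r)$ preserves $A_\psi$ if and only if
$g\xi g^{-1}\equiv a\xi\pmod{p^r}$ for a unit $a$. Comparing determinants gives
$a\equiv\pm1\pmod{p^{r-e}}$, which leaves at most $2p$ values of $a$. As $\xi$ is
not scalar modulo $p$, its centralizer in $M_2(\ZZ/p^r)$ is $(\ZZ/p^r)[\xi]$.
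Hence the stabilizer of $A_\psi$ in $\PGL_2(\ZZ/p^r)$ has order $O(p^r)$, and
$A_\psi$ has $\gg p^{2r}$ conjugates under $K$.

The corresponding conjugates of $\varepsilon$ are orthogonal idempotents, and they
all have the same rank on $H_1(B_m(\CC),\QQ)$. By Theorem~\ref{thm-dim},
\begin{equation}\label{eq-dimW}
\dim_\QQ W\ll p^{2m-2r}\ll p^m.
\end{equation}

\smallskip
\emph{Step 4: a correspondence of bounded degree.}
Put $t:=\exp(p\xi)\in K$. It commutes with $\xi$, hence with $\varepsilon$, so it
acts on $W$ with finite order. We have
\[
t^{p^{m-r-1}}\equiv1+p^{m-r}\xi\pmod{p^m},\qquad\tr(\xi^2)=2\beta\gamma.
\]
So the image of $t^{p^{m-r-1}}$ in $A/A_\psi$ has order $p^{r-e}>1$. It follows
that every eigenvalue of $t$ on $W$ has order exactly $p^{m-1-e}$. Thus $t$ makes
$W$ a vector space over $\QQ(\zeta)$, where $\zeta$ is a root of unity of this
order. By \eqref{eq-dimW}, its dimension $b$ over $\QQ(\zeta)$ is $O(1)$.

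The operator $T_\ell$ is $\QQ(\zeta)$-linear on $W$. Its eigenvalues are algebraic
integers whose conjugates all have absolute value at most $2\sqrt\ell$. So its
characteristic polynomial has coefficients in $\ZZ[\zeta]$, and all their
conjugates have absolute value at most $(1+2\sqrt\ell)^b$. By
Lemma~\ref{lem-cyclotomic}, each coefficient is a sum of $O(1)$ terms
$\pm\zeta^i$.

Replacing $\zeta$ by $t$, we obtain a monic polynomial $P$ of degree $b$ over
$\ZZ[K/K_m]$ such that $P(T_\ell)$ kills $W$ and multiplies mass by $O(1)$. If
$W=0$, we take $P=1$. In either case $P(T_\ell)\varepsilon=0$ in
$\End(B_m)\otimes\QQ$. By Steps 1 and 2, the class of $P(T_\ell)D'$ is torsion.

Since $D'\neq0$, Lemma~\ref{lem-criterion}, \eqref{eq-mass} and \eqref{eq-Dprime}
give
\[
\frac1{2000}<|P(T_\ell)D'|\ll p^{r-n}\deg x.
\]
As $r\leq(n+1)/4$, we conclude that $\deg x\gg p^{3n/4}$.
\end{proof}

\section{Degrees along a chain of isogenies}

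In this section we deduce the main results. We first restate
Proposition~\ref{prop-key} in terms of degrees, and then apply it to the segments
of the path $(j_0,\dots,j_n)$. The constant $c$ is that of
Proposition~\ref{prop-key}.

\begin{proposition}\label{prop-dichotomy}
Let $x$ be the closed point of $X_0(p^n)$ given by a non-CM path
$(j_0,\dots,j_n)$, and suppose that $\deg x\leq c\,p^{3n/4}$. Then at least one of
the following holds.
\begin{enumerate}
\item[(a)] We have $\deg x=p\deg\pi_i(x)$ for $i=1$ or $i=2$.
\item[(b)] Some element of $G_\QQ$ interchanges $j_1$ and $j_{n-1}$.
\end{enumerate}
\end{proposition}

\begin{proof}
The divisor $\Pi x$ is supported above the closed point $\pi(x)$, and $w\Pi x$ is
supported above $w\pi(x)$. If $\Pi x\neq0$, these closed points coincide by
Proposition~\ref{prop-key}. This gives (b).

Suppose that $\Pi x=0$. On a fibre of $\pi$ that meets $x$, the divisor $x$ is a
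nonzero function on a $p\times p$ grid with values in $\{0,1\}$. As $\Pi$ kills
it, it is the sum of a function of the row and a function of the column. If both
summands were nonconstant, their sum would take at least three values. So $x$
contains a full row or a full column, that is, a full fibre of some $\pi_i$. This
gives (a).
\end{proof}

\begin{lemma}\label{lem-center}
Let $(j_0,\dots,j_n)$ be a path of algebraic non-CM $j$-invariants without
backtracking. The sum $a+b$ is the same for all pairs $a<b$ such that $j_a$ and
$j_b$ are Galois conjugate.
\end{lemma}

\begin{proof}
Let $G\subset G_\QQ$ be the stabilizer of the tree containing the path. It acts on
this tree with finite orbits, so it fixes the centre $o$ of an orbit. Let
$\kappa\in[0,n]$ be the position of the point of the path nearest to $o$. The
distance from $o$ to $j_i$ is then $|i-\kappa|$ plus a constant. An automorphism
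sending $j_a$ to $j_b$ lies in $G$, so $|a-\kappa|=|b-\kappa|$. Hence
$a+b=2\kappa$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm-main}}
For $0\leq a\leq b\leq n$, put $d(a,b):=[\QQ(j_a,j_b):\QQ]$. A path in a tree is
determined by its ends, so $d(a,b)$ is the degree of the point
$(j_a,\dots,j_b)$ of $X_0(p^{b-a})$. It does not increase when $[a,b]$ is
shortened, and $d_0\leq d(a,b)\leq d$.

Start with $[a,b]=[0,n]$. As long as $d(a,b)\leq c\,p^{3(b-a)/4}$, we have
$b-a\geq8$, and we shorten the segment by one using
Proposition~\ref{prop-dichotomy}.
\begin{itemize}
\item If (a) holds, remove an end so that $d(a,b)$ is divided by $p$.
\item Otherwise $j_{a+1}$ and $j_{b-1}$ are interchanged, and we remove the left
end.
\end{itemize}
Suppose that the process stops after $s$ steps of the first kind and $k$ steps of
the second kind, at a segment of length $L$ and degree $\delta$. Then
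\begin{equation}\label{eq-process}
n=L+s+k,\qquad p^L<(\delta/c)^{4/3},\qquad p^s\leq d/\delta,\qquad
d_0\leq\delta\leq d.
\end{equation}

By Lemma~\ref{lem-center}, all steps of the second kind start from segments with
the same value of $a+b$. This has two consequences. First, every step changes
$a+b$, so no two steps of the second kind are consecutive, and $k\leq s+1$.
Second, the distances between the $k$ interchanged pairs are distinct, have the
same parity, and are at least $2$. Hence $p^{2k}\leq M$.

Combining these two bounds with \eqref{eq-process}, we obtain
\[
p^n\leq c^{-4/3}\,\delta^{1/3}\,d\,M^{1/2}\leq c^{-4/3}M^{1/2}d^{4/3}
\]
and
\[
p^n\leq p\,c^{-4/3}\,\delta^{-2/3}d^2\leq p\,c^{-4/3}\,d_0^{-2/3}d^2.
\]
This proves the theorem. \qed

\subsection{Proof of Corollary~\ref{cor-main}}
If an automorphism interchanges $j_a\neq j_b$, it induces an involution of the
subfield $\QQ(j_a,j_b)$ of $F$. So $M=1$ under the hypothesis of (1).

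For (2), fix $\eta>0$, and choose an integer $D$ with $C_pD^{-2/3}\leq\eta$. If
$d_0\geq D$, then $p^n\leq\eta d^2$ by Theorem~\ref{thm-main}. Otherwise some
$j_a$ has degree less than $D$. The group $\PGL_2(\ZZ_p)$ acts transitively on the
$(p+1)p^{n-1}$ paths of length $n$ that have $j_a$ in position $a$. We apply
Theorem~\ref{thm-CT} to a curve over $\QQ(j_a)$ with invariant $j_a$, and find
that $d\geq p^n/I(p,D)$. Thus $p^n\leq\max\{\eta d^2,\,I(p,D)\,d\}$ in all cases,
which proves (2). \qed

\begin{remark}\label{rmk-small-p}
The exponent $4/3$ comes only from the factor $p^r$ in \eqref{eq-Dprime}. If there
are no exceptional forms, then Lemma~\ref{lem-criterion} applies to $D$ itself
with $P=1$. The argument above then gives $p^n\ll M^{1/2}d$ and $p^n\ll d^2/d_0$.

This happens for $p=3,5,7$. For these primes, every odd two-dimensional mod $p$
representation of $G_S$ is reducible \cite{Kha}. So the reduction of $V_f$ is an
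extension of powers of the cyclotomic character. Moreover $H^2(G_S,\FF_p(i))=0$
for all $i$, because $\ZZ[\mu_p,1/p]$ has trivial class group and trivial Brauer
group. Hence $H^2(G_S,V_f)=0$, and $f$ is not exceptional by
Lemma~\ref{lem-H2}(2).
\end{remark}

\appendix
\section{Two elementary lemmas}

We prove here two facts used above. The first goes back to Cassels \cite{Cas}.

\begin{lemma}\label{lem-cyclotomic}
Let $\zeta$ be a root of unity of order $p^s$, with $s\geq1$. If all conjugates of
$\alpha\in\ZZ[\zeta]$ have absolute value at most $R$, then $\alpha$ is a sum of
at most $(p-1)R^2$ terms $\pm\zeta^i$.
\end{lemma}

\begin{proof}
Let $\mu(\alpha)$ be the mean of the squared absolute values of the conjugates of
$\alpha$, and put $\omega:=\zeta^{p^{s-1}}$. Write
\[
\alpha=\sum_{0\leq i<p^{s-1}}\alpha_i\zeta^i,\qquad
\alpha_i=\sum_{j=0}^{p-2}a_{ij}\omega^j,\qquad a_{ij}\in\ZZ.
\]
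For $0<|i|<p^{s-1}$, the trace of $\zeta^i$ to $\QQ(\omega)$ is zero. Hence
$\mu(\alpha)=\sum_i\mu(\alpha_i)$. By the Cauchy--Schwarz inequality,
\[
(p-1)\mu(\alpha_i)=p\sum_ja_{ij}^2-\Bigl(\sum_ja_{ij}\Bigr)^2\geq\sum_ja_{ij}^2.
\]
Therefore $\sum_{i,j}|a_{ij}|\leq\sum_{i,j}a_{ij}^2\leq(p-1)R^2$.
\end{proof}

\begin{lemma}\label{lem-dense}
The matrix coefficients of the representations $W_k$ with $4\mid k$ span a dense
subspace of $C(K)$.
\end{lemma}

\begin{proof}
Let $L=\QQ_p(\vartheta)$ have degree greater than $12$. It suffices to prove the
statement after extending scalars to $L$. For
$g=\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)$, put
\[
P_g(X):=a+bX+cX^2+dX^3,\qquad u(g):=P_g(\vartheta)^2/\det g.
\]
Then $u$ is a nowhere vanishing continuous function on $K$. Since
$P_g(\vartheta)=(1,\vartheta^2)\,g\,(1,\vartheta)^{\mathrm t}$, the function $u^j$
is a matrix coefficient of $W_{2j+2}\otimes L$.

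If $u(g)^2=u(g')^2$, then $P_g^4$ and $P_{g'}^4$ are proportional, because they
have degree at most $12$. So $g=g'$ in $K$, and $u^2$ separates points. By the
non-archimedean Stone--Weierstrass theorem, $L[u^2]$ is dense in $C(K)\otimes L$.
Hence so is $uL[u^2]$. This space is spanned by the $u^j$ with $j$ odd, and for
these $4\mid2j+2$.
\end{proof}

\begin{thebibliography}{BKNO}

\bibitem[Abr]{Abr} D.~Abramovich, \emph{A linear lower bound on the gonality of
modular curves}, Internat. Math. Res. Notices (1996), no.~20.

\bibitem[BLLS]{BLLS} N.~Bergeron, P.~Linnell, W.~L\"uck and R.~Sauer, \emph{On the
growth of Betti numbers in $p$-adic analytic towers}, Groups Geom. Dyn.
\textbf{8} (2014).

\bibitem[BKNO]{BKNO} A.~Burungale, S.~Kobayashi, K.~Nakamura and K.~Ota, \emph{A
local sign decomposition for symplectic self-dual Galois representations of rank
two}, preprint (2025).

\bibitem[CT]{CT} A.~Cadoret and A.~Tamagawa, \emph{A uniform open image theorem
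for $\ell$-adic representations, II}, Duke Math. J. \textbf{162} (2013).

\bibitem[CE]{CE} F.~Calegari and M.~Emerton, \emph{Bounds for multiplicities of
unitary representations of cohomological type in spaces of cusp forms}, Ann. of
Math. \textbf{170} (2009).

\bibitem[Cas]{Cas} J.~W.~S.~Cassels, \emph{On a conjecture of R.~M.~Robinson about
sums of roots of unity}, J. Reine Angew. Math. \textbf{238} (1969).

\bibitem[Che]{Che} G.~Chenevier, \emph{The $p$-adic analytic space of
pseudocharacters of a profinite group and pseudorepresentations over arbitrary
rings}, London Math. Soc. Lecture Note Ser. \textbf{414} (2014).

\bibitem[DKSS]{DKSS} M.~Derickx, S.~Kamienny, W.~Stein and M.~Stoll, \emph{Torsion
points on elliptic curves over number fields of small degree}, Algebra Number
Theory \textbf{17} (2023).

\bibitem[DS]{DS} M.~Derickx and M.~Stoll, \emph{Prime order torsion on elliptic
curves over number fields. Part I: Asymptotics}, preprint (2025).

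\bibitem[Fre]{Fre} G.~Frey, \emph{Curves with infinitely many points of fixed
degree}, Israel J. Math. \textbf{85} (1994).

\bibitem[FH]{FH} S.~Friedberg and J.~Hoffstein, \emph{Nonvanishing theorems for
automorphic $L$-functions on $\mathrm{GL}(2)$}, Ann. of Math. \textbf{142} (1995).

\bibitem[GR]{GR} \'E.~Gaudron and G.~R\'emond, \emph{Th\'eor\`eme des p\'eriodes
et degr\'es minimaux d'isog\'enies}, Comment. Math. Helv. \textbf{89} (2014).

\bibitem[Har]{Har} M.~Harris, \emph{$p$-adic representations arising from descent
on abelian varieties}, Compositio Math. \textbf{39} (1979); correction,
\textbf{121} (2000).

\bibitem[Hid]{Hid} H.~Hida, \emph{Hecke fields of analytic families of modular
forms}, J. Amer. Math. Soc. \textbf{24} (2011).

\bibitem[HNS]{HNS} Y.~Hu, P.~Nelson and A.~Saha, \emph{Some analytic aspects of
automorphic forms on $\mathrm{GL}(2)$ of minimal type}, Comment. Math. Helv.
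\textbf{94} (2019).

\bibitem[Kat]{Kat} K.~Kato, \emph{$p$-adic Hodge theory and values of zeta
functions of modular forms}, Ast\'erisque \textbf{295} (2004).

\bibitem[Kha]{Kha} C.~Khare, \emph{Serre's modularity conjecture: the level one
case}, Duke Math. J. \textbf{134} (2006).

\bibitem[KZ]{KZ} W.~Kohnen and D.~Zagier, \emph{Values of $L$-series of modular
forms at the center of the critical strip}, Invent. Math. \textbf{64} (1981).

\bibitem[Maz]{Maz} B.~Mazur, \emph{Rational isogenies of prime degree}, Invent.
Math. \textbf{44} (1978).

\bibitem[Mer]{Mer} L.~Merel, \emph{Bornes pour la torsion des courbes elliptiques
sur les corps de nombres}, Invent. Math. \textbf{124} (1996).

\bibitem[Nek]{Nek} J.~Nekov\'a\v r, \emph{Some consequences of a formula of Mazur
and Rubin for arithmetic local constants}, Algebra Number Theory \textbf{7}
(2013).

\bibitem[NS]{NS} J.-L.~Nicolas and J.-P.~Serre, \emph{Formes modulaires modulo
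$2$: structure de l'alg\`ebre de Hecke}, C. R. Math. Acad. Sci. Paris
\textbf{350} (2012).

\bibitem[Par]{Par} P.~Parent, \emph{Bornes effectives pour la torsion des courbes
elliptiques sur les corps de nombres}, J. Reine Angew. Math. \textbf{506} (1999).

\bibitem[ST]{ST} P.~Schneider and J.~Teitelbaum, \emph{Banach space
representations and Iwasawa theory}, Israel J. Math. \textbf{127} (2002).

\bibitem[Ser]{Ser} J.-P.~Serre, \emph{Divisibilit\'e de certaines fonctions
arithm\'etiques}, Enseign. Math. \textbf{22} (1976).

\bibitem[WE]{WE} C.~Wang-Erickson, \emph{Algebraic families of Galois
representations and moduli spaces}, Math. Ann. \textbf{371} (2018).

\end{thebibliography}

\end{document}
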